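# Isolated singularities of the conformally invariant equation of every real order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive singular solutions of $(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}}$ in $\mathbb R^n\setminus\{0\}$, in integral form, for every $n\ge1$ and every real $0<\sigma<n/2$. Up to dilation they form a single family of periodic Fowler solutions, parametrized by a Hamiltonian. These solutions are nondegenerate, and local singular solutions converge to one of them at a power rate. This settles the classification problem of Jin and Xiong.

## 1. Introduction

Throughout, $n\ge1$, $0<\sigma<n/2$, and
$$a=\tfrac n2-\sigma,\qquad b=\tfrac n2+\sigma,\qquad p=b/a .$$
With $c_{n,\sigma}$ the constant of the Riesz potential $(-\Delta)^{-\sigma}$, consider
$$u(x)=c_{n,\sigma}\int_{\mathbb R^n}\frac{u(y)^p}{|x-y|^{n-2\sigma}}\,dy\quad(x\neq0),\qquad 0<u\in C(\mathbb R^n\setminus\{0\}).\tag{1.1}$$
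Solutions bounded near $0$ are the standard bubbles [CLO, Li]. We call the others *singular*.

For $u=|x|^{-a}v(\log|x|)$, the equation becomes
$$v=K*v^p,\qquad K(t)=c_{n,\sigma}\int_{\mathbb S^{n-1}}(2\cosh t-2\theta_1)^{-a}\,d\theta.\tag{1.2}$$
For bounded $v$ this is $Pv=v^p$, where $D=d/dt$ and
$$P=\Theta(D),\qquad \Theta(z)=4^\sigma\frac{\Gamma(\frac{b+z}2)\Gamma(\frac{b-z}2)}{\Gamma(\frac{a+z}2)\Gamma(\frac{a-z}2)}.$$
Two explicit solutions are
$$v_{\rm cyl}=\Theta(0)^{\frac1{p-1}},\qquad v_{\rm sph}=(\Gamma(b)/\Gamma(a))^{\frac1{p-1}}(\cosh t)^{-a}.$$

### Previous results

Jin and Xiong [JX] constructed periodic solutions of (1.2) for all $n$ and $\sigma$. They also proved sharp blow-up rates and asymptotic symmetry for local solutions, and posed the classification as an open question. It has been answered in these cases:

- $\sigma=1$, by Caffarelli, Gidas and Spruck [CGS]; see also [KMPS].
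- $\sigma=2$, by Frank and König [FK], and every integer $\sigma$, with nondegeneracy, by König [Kö].
- $\sigma<1$ close to $1$, by Andrade, DelaTorre, do Ó, Ratzkin and Wei [A+].
- $\sigma=1/2$, by Jin, Liao and Xiong [JLX] and by Bogo [B]. In a sequel, described in [JLX, Kö], Jin, Liao and Xiong extend their results to $0<\sigma<1$, $n\ge2$.

These proofs use either the Caffarelli–Silvestre extension or the factorization of $P$ into second order differential operators. Neither is available for non-integer $\sigma>1$.

### Results

Let $H$ be the conserved quantity (2.2) below, and put $H_{\rm cyl}=H(v_{\rm cyl})=\frac\sigma n v_{\rm cyl}^{p+1}$. The function $\Theta(i\xi)$ has positive derivative for $\xi>0$. Define $\xi_0>0$ by $\Theta(i\xi_0)=p\,\Theta(0)$.

**Theorem 1 (classification).** *There are positive, even, periodic functions $v_h$, $0<h\le H_{\rm cyl}$, with $H(v_h)=h$, such that the singular solutions of (1.1) are exactly*
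$$u(x)=|x|^{-a}v_h(\log|x|+\tau),\qquad \tau\in\mathbb R .$$
*Here $v_{H_{\rm cyl}}=v_{\rm cyl}$. For $h<H_{\rm cyl}$, the function $v_h$ and its least period $T_h$ depend smoothly on $h$, and $v_h'<0$ on $(0,T_h/2)$. As $h\uparrow H_{\rm cyl}$, we have $v_h\to v_{\rm cyl}$ and $T_h\to2\pi/\xi_0$. As $h\downarrow0$, we have $v_h\to v_{\rm sph}$ locally and $T_h\to\infty$.*

**Theorem 2 (nondegeneracy).** *Let $|x|^{-a}w(\log|x|,x/|x|)$ solve the linearization of (1.1) at $|x|^{-a}v_h(\log|x|)$. Suppose $w$ is continuous and grows at most polynomially in its first variable. Then $w\in\operatorname{span}\{v_h',\partial_hv_h\}$ if $h<H_{\rm cyl}$, and $w\in\operatorname{span}\{\cos\xi_0t,\sin\xi_0t\}$ if $h=H_{\rm cyl}$.*

**Theorem 3 (local behavior).** *Let $0<u\in C(B_1\setminus\{0\})\cap L^p(B_1)$ and $0<u_0\in C^\infty(B_1)$ satisfy*
$$u(x)=c_{n,\sigma}\int_{B_1}\frac{u(y)^p}{|x-y|^{n-2\sigma}}\,dy+u_0(x),\qquad \liminf_{x\to0}|x|^au(x)>0 .$$
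*Then $u=u_*(1+O(|x|^\alpha))$ as $x\to0$, for some $\alpha>0$ and a unique singular solution $u_*$ of (1.1).*

The lower bound assumed in Theorem 3 is proved in [JX, Theorem 1.3] for every nonremovable singularity when $u_0$ is $\sigma$-harmonic in the sense specified there. In particular, by [JX, §2], Theorem 3 applies to all positive singular solutions of $(-\Delta)^mu=u^{\frac{n+2m}{n-2m}}$ in a punctured ball with $(-\Delta)^ju\ge0$ for $j<m$.

To my knowledge, all three theorems are new for every non-integer $\sigma>1$, and for $n=1$. I do not address monotonicity of the period or of the necksize.

### Method

The main task is to show that the slowly growing solutions of $Pw=Vw$ form a space of dimension at most two. Here $V$ arises from two arbitrary solutions, so it is not known to be periodic. We split the parameters into two ranges.

- **Range I:** $\sigma\le3$; or $a<3$; or $\sigma\le\sigma_0$ and $a\le a_0$ for some $(\sigma_0,a_0)\in\{(4,25),(5,12),(7,7)\}$.
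- **Range II:** all other parameters.

In Range I (§3) we use a multiplier inequality in the spirit of Popov's frequency criterion [P] and the monotonicity formula of [FLS].

In Range II (§4) we prove an oscillation theorem. König [Kö] uses the variation diminishing property of $K$, which fails for non-integer $\sigma$. We show that it survives on functions whose neighboring bumps have comparable weight. The sharp upper bound for $V$ then forces this comparability.

The passage from linear theory to classification (§5) follows the Hamiltonian continuation scheme of [JLX] and the reflection argument of [FK]. All numerical values below are evaluations of elementary functions.

## 2. Preliminaries

### 2.1. Kernels

For $0<c<d$ and $s=(d-c)/2$, put
$$e_{c,d}(t)=\frac{2^{1-s}}{\Gamma(s)}e^{-ct}(1-e^{-2t})^{s-1}\mathbf 1_{t>0},\qquad K_{c,d}(t)=\int_0^\infty e_{c,d}(r)\,e_{c,d}(r+|t|)\,dr .$$
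The Laplace transform of $e_{c,d}$ is $2^{-s}\Gamma(\frac{c+z}2)/\Gamma(\frac{d+z}2)$, so $K=K_{a,b}$. We identify kernels with convolution operators.

By Bochner's relation, $K_l:=K_{a+l,b+l}$ represents the Riesz potential on spherical harmonics of degree $l$. Directly from the definition,
$$0<K_{l+1}(t)<e^{-|t|}K_l(t)\qquad(t\ne0).\tag{2.1}$$

The operator $P$ is elliptic of order $2\sigma$, and $\Theta$ is holomorphic for $|\operatorname{Re}z|<b$. By residues, the kernel of $P$ away from $0$ is $\sum_{j\ge0}d_je^{-(b+2j)|t|}$, and all $d_j$ are nonzero if $\sigma\notin\mathbb N$. Thus $P$ acts on functions of growth $e^{\gamma|t|}$ for any $\gamma<b$. The usual interior estimates hold, with tails weighted by $e^{-\gamma|t-s|}$.

### 2.2. The Hamiltonian

For $v\ge0$ bounded together with all its derivatives, put $f=Pv$ and
$$H_v(t)=\int_0^\infty|K'(r)|\int_{t-r}^tf(s)f(s+r)\,ds\,dr-\frac{v(t)^{p+1}}{p+1}.\tag{2.2}$$
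Since $K$ decreases on $(0,\infty)$, the first term has derivative $fv'$. Hence $H_v'=(Pv-v^p)v'$, and $H_v$ is a constant $H(v)$ when $v$ is a solution.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ for $t\le-1$ and $\chi=1$ for $t\ge1$. Define the antisymmetric form
$$W(w_1,w_2)=\langle[P,\chi]w_1,w_2\rangle .$$
For decaying functions it equals $\int\chi(w_1Pw_2-w_2Pw_1)$. Integration by parts and a cutoff argument give
$$\mathcal H(v):=\int\chi'H_v=\int\chi'\Big(\tfrac12vPv-\frac{v^{p+1}}{p+1}\Big)-\tfrac12W(v',v),$$
and also $W(w',v)=W(v',w)+\int\chi'(vPw-wPv)$. So at a positive solution $v$,
$$\mathcal H(v+w)-\mathcal H(v)=-W(v',w)-\tfrac12W(w',w)+\tfrac12\!\int\!\chi'w(P-pv^{p-1})w+O\Big(\!\int\!\chi'|w|^3\Big).\tag{2.3}$$

### 2.3. A priori estimates

Let $\mathcal S$ be the set of bounded solutions of (1.2) with $\inf v>0$. Let $\overline{\mathcal S}$ consist of $\mathcal S$, the function $0$, and the translates of $v_{\rm sph}$. Both sets carry the $C^\infty_{\rm loc}$ topology.

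**Lemma 2.1.** *The singular solutions of (1.1) are the functions $|x|^{-a}v(\log|x|)$ with $v\in\mathcal S$. Every $v\in\overline{\mathcal S}$ satisfies $|v'|\le av$ and $|v^{(j)}|\le C_jv$. The set $\overline{\mathcal S}$ is compact, and $H$ is continuous on it and vanishes outside $\mathcal S$.*

*Proof.* We use moving spheres as in [Li]. Let $u$ be singular; it is smooth away from $0$. For $0<\lambda<|x|$, let $u_{x,\lambda}$ be its Kelvin transform in $B=B_\lambda(x)$. In $B$,
$$u_{x,\lambda}-u=\int_B\mathcal K(\cdot,z)\,(u_{x,\lambda}^p-u^p)(z)\,dz,\qquad 0<\mathcal K(y,z)\le C|y-z|^{-2a}.$$
With $D_\lambda=B\cap\{u>u_{x,\lambda}\}$, this gives
$$\sup\nolimits_B(u-u_{x,\lambda})_+\le C|D_\lambda|^{2\sigma/n}\sup\nolimits_B(u-u_{x,\lambda})_+ .$$
So $D_\lambda$ is empty whenever its measure is small, in particular for small $\lambda$. If it is empty, then $u<u_{x,\lambda}$ in $B$, because $u_{x,\lambda}$ is unbounded there. Then $|D_{\lambda'}|$ is small for $\lambda'$ near $\lambda$. Hence $u\le u_{x,\lambda}$ in $B$ for all $\lambda\le|x|$.

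Letting $B$ tend to a half-space shows that $u$ is radial and nonincreasing. Taking $\lambda=|x|$ and differentiating at $2x$ gives $ru'+2au\ge0$. Thus $|v'|\le av$.

For any nonnegative solution with $|v'|\le av$ we have $v\ge v^p\int Ke^{-b|t|}$. Such solutions are therefore uniformly bounded. By interior estimates they satisfy $|v^{(j)}|\le C_jv$ and form a compact set, on which $H$ is continuous.

It remains to show that if such a $v\ne0$ has $\inf v=0$, then it is a translate of $v_{\rm sph}$. Translates of $v$ tend to $0$, so $H(v)=0$. Put $A_\pm(t)=\int_0^\infty e^{-as}v(t\pm s)^p\,ds$ and $\Sigma=A_++A_-$. Both $K$ and $|K'|$ are comparable to $e^{-a|t|}$ for $|t|\ge1$. Hence $\Sigma$ is comparable to $v$, and $H=0$ gives $A_+A_-\le C\Sigma^{p+1}$. Therefore
$$|\Sigma'|=a|A_+-A_-|\ge a\Sigma(1-C\Sigma^{p-1}).$$
Starting where $\Sigma$ is small, we obtain $v=O(e^{-a|t|})$ at one end. So $u$ or its Kelvin transform is bounded near $0$, and is a bubble. ∎

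**Lemma 2.2.** *Let $v\in\mathcal S$ and $V=pv^{p-1}$. The functions $\phi_\pm=e^{\pm t}(av\pm v')$ are comparable to $e^{\pm t}$ and satisfy $\phi_\pm=K_1(V\phi_\pm)$. Moreover*
$$V\le M:=\Gamma(b+1)/\Gamma(a+1).$$

*Proof.* For real $\lambda,\mu$ let
$$Q_q=\lambda^2e^{2t}(q+D)(q+2+D)+2\lambda\mu(q^2-D^2)+\mu^2e^{-2t}(q-D)(q+2-D).$$
Applying $\Gamma(z+1)=z\Gamma(z)$ to the symbols gives
$$e^{\pm t}(a\pm D)K=K_1e^{\pm t}(b\pm D),\qquad Q_aK=K_2Q_b .$$
The first identity gives the equation for $\phi_\pm$. The lower bound follows from it, because the integral of $av\pm v'\ge0$ over any long interval is bounded below.

Write $v=\rho^{-a}$. A direct computation gives
$$Q_q\rho^{-q}=q\rho^{-q-2}\big[(q+1)Y^2+\rho(\rho-\rho'')Z^2\big],$$
where $Y=\lambda e^t(\rho-\rho')+\mu e^{-t}(\rho+\rho')$ and $Z=\lambda e^t-\mu e^{-t}$. Thus $Q_bv^p\ge VQ_av$, so $y=Q_av$ satisfies $y\ge K_2(Vy)$.

The function $\psi=e^t\phi_++e^{-t}\phi_-$ is comparable to $\cosh2t$. By (2.1), $K_2(V\psi)\le\theta\psi$ for some $\theta<1$. Since $|y|\le C\psi$, we get $\sup(y_-/\psi)\le\theta\sup(y_-/\psi)$. So $y\ge0$.

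Given $t_0$, choose $\lambda>0>\mu$ with $Y(t_0)=0$. This yields $\rho''\le\rho$ everywhere. Hence $\rho\le A\cosh(t-t_1)$, where $A,t_1$ are chosen so that both sides agree to first order at $t_0$. Since $K\cosh^{-b}=\frac{\Gamma(a)}{\Gamma(b)}\cosh^{-a}$, equation (1.2) at $t_0$ gives $A^{-2\sigma}\le\Gamma(b)/\Gamma(a)$. Finally $V(t_0)=p\rho(t_0)^{-2\sigma}\le pA^{-2\sigma}\le M$. ∎

For $v_1,v_2\in\mathcal S$, the difference $w=v_1-v_2$ solves $Pw=Vw$ with $V=p\int_0^1(sv_1+(1-s)v_2)^{p-1}ds$. This potential has bounded derivatives of all orders, and
$$0<\inf V,\qquad V\le M,\qquad |V'|\le2\sigma V.\tag{2.4}$$

### 2.4. Planar potentials

Let $0<\gamma<b$ and $\mathcal X=\cosh(\gamma t)H^{2\sigma+1}(\mathbb R)$. Let $\mathcal E$ be the kernel of $P-V$ in $\mathcal X$. Suppose that the two operators
$$P-V:e^{\pm\gamma t}H^{2\sigma+1}\to e^{\pm\gamma t}H^1$$
have inverses $G_\pm$.

The commutator $[P,\chi]$ maps $\mathcal X$ compactly into $\cosh(\gamma t)^{-1}H^1$, and $G_+-G_-$ maps the latter space into $\mathcal E$. For $w\in\mathcal E$ we have $G_+[P,\chi]w=\chi w$ and $G_-[P,\chi]w=(\chi-1)w$. Hence
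$$(G_+-G_-)[P,\chi]\ \text{ is a projection of }\mathcal X\text{ onto }\mathcal E.\tag{2.5}$$
The operators $G_\pm$ are mutually adjoint. So $\langle w,\phi\rangle=-W(w,(G_+-G_-)\phi)$ for $w\in\mathcal E$ and test functions $\phi$. Thus $W$ is nondegenerate on $\mathcal E$.

Call $V$ **planar** if, for some $\gamma$, both inverses exist and $\dim\mathcal E\le2$. If $v\in\mathcal S$ and $pv^{p-1}$ is planar, we conclude:

**(N1)** If $v$ is nonconstant, $w\in\mathcal E$ and $W(v',w)=0$, then $w\in\mathbb Rv'$.

**(N2)** If $v=v_{\rm cyl}$, then $\mathcal E=\operatorname{span}\{\cos\xi_0t,\sin\xi_0t\}$, and $W(w',w)\ne0$ for $0\neq w\in\mathcal E$.

## 3. The linear theory in Range I

**Proposition A.** *In Range I, every bounded $V\ge0$ with $|V'|\le2\sigma V$ is planar. The exponent $\gamma$ depends only on $n,\sigma$, and the norms of $G_\pm$ are bounded in terms of $n,\sigma,\sup V$.*

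*Proof.* We show below that there are $\gamma\in(a,\min(b,a+2))$ and $\beta\ge\sigma$ with
$$\operatorname{Re}\frac{\Theta(\gamma+i\xi)}{\beta+i\xi}<0\qquad(\xi\in\mathbb R).\tag{3.1}$$
Granting this, let $L=\Theta(\gamma+D)-V$. We have $\int Vy(\beta y+y')=\int(\beta V-V'/2)y^2\ge0$. So for a positive continuous $q$,
$$\int q(\xi)|\hat y|^2\,d\xi\le|\langle Ly,\beta y+y'\rangle| .$$
This controls low frequencies. Ellipticity gives $\|y\|_{H^{2\sigma+1}}\le C\|Ly\|_{H^1}+C\|y\|_{H^1}$. Together these yield $\|y\|_{H^{2\sigma+1}}\le C\|Ly\|_{H^1}$.

The same estimate holds for $\theta V$, $0\le\theta\le1$. The method of continuity gives $G_+$, and reflection gives $G_-$. The projection (2.5) depends continuously on $\theta$, so its rank is constant. At $\theta=0$ the rank is two, since the only zeros of $\Theta$ with $|\operatorname{Re}z|\le\gamma$ are the simple zeros $\pm a$.

To prove (3.1), write $z=\gamma+2iy$ with $y\ge0$.

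*The case $\sigma<1$.* Take $\gamma=n/2$ and $\beta=\sigma$, so that $\beta+2iy=z-a$. For $y>0$ let $J(x)=\sum_{j\ge0}y/((x+j)^2+y^2)$, the imaginary part of the digamma function at $x+iy$. Then
$$\arg\frac{-\Theta(z)}{z-a}=\int_{\sigma/2}^{1-\sigma/2}J+\int_{(n-\sigma)/2}^{(n+\sigma)/2}J .$$
The last integral is largest for $n=1$. The function $J(x)+J(1-x)$ is a periodic Poisson kernel, strictly decreasing on $[0,\frac12]$. So that integral is less than $\int_0^{\sigma/2}J+\int_{1-\sigma/2}^1J$. The argument therefore lies strictly between $0$ and $\int_0^1J=\pi/2$. At $y=0$ it is $0$.

*The case $\sigma\ge1$.* Take $\gamma=a+\delta\ge1$ with $0<\delta\le1$, and $\beta=b-2+\gamma\ge\sigma$. Put $x=1-\delta/2$, $\mu=\sigma-1$ and $\nu=\gamma-1$. Then
$$\arg\frac{-\Theta(z)}{b-2+z}=\arctan\frac{2y}\delta-\Omega,$$
where
$$\Omega=\arg\frac{\Gamma(x+\mu+iy)\Gamma(x+\nu+iy)}{\Gamma(x+iy)\Gamma(x+\mu+\nu+iy)}=\int_0^\mu\!\!\int_0^\nu\sum_{j\ge0}\frac{2y(x+s+t+j)}{((x+s+t+j)^2+y^2)^2}\,dt\,ds .$$
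So $\Omega$ is nonnegative, and it is symmetric and increasing in $(\mu,\nu)$. It suffices to prove $\Omega<\frac\pi2+\arctan(2y/\delta)$. For integer $\mu$,
$$\Omega=\sum_{j=0}^{\mu-1}\Big(\arctan\frac y{x+j}-\arctan\frac y{x+\nu+j}\Big).\tag{3.2}$$
If $\min(\mu,\nu)\le2$, then $\Omega<\frac\pi2+\arctan(y/x)$, which suffices because $x\ge\delta/2$. This covers $\sigma\le3$, with $\gamma=a+1$. It also covers $a<3$, with $\gamma=\min(a+1,3)$.

For the three rectangles we may assume $a\ge3$, and we take $\delta$ small. Since $\Omega=O(y)$ near $y=0$, it suffices to bound $\Omega$ by a constant less than $\pi$ at each corner $(\sigma_0,a_0)$. Pair the terms of (3.2) in reverse order, and use
$$\arctan\frac yr-\arctan\frac yR\le\arcsin\frac{R-r}{R+r}\qquad(0<r\le R).$$
As $\delta\to0$, the resulting bound tends to
$$\sum_{j=1}^{\sigma_0-1}\arcsin\Big(1-\frac{2j}{a_0+\sigma_0-1}\Big).$$
At the three corners this is less than $3.125$, $3.113$ and $3.047$, respectively. ∎

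## 4. The linear theory in Range II

**Proposition B.** *In Range II, let $V$ have bounded derivatives of all orders, with $0<\inf V$ and $V\le M$. There is $\varepsilon>0$ such that, if $Pw=Vw$, $|w|\le Ce^{\varepsilon|t|}$ and $w(t_0)=w'(t_0)=0$ for some $t_0$, then $w\equiv0$.*

Put $m=\lceil\sigma\rceil-1$. Range II consists of the cases
$$m=3,\ a>25;\qquad m=4,\ a>12;\qquad m\in\{5,6\},\ a>7;\qquad m\ge7,\ a\ge3.$$
In this section,
$$c=a+2(m-2),\quad B=c+2,\quad \alpha=\sigma-m+1\in(1,2],\quad k=K_{c,b},\quad \omega(x)=e^{-cx}(1-e^{-2x})^2 .$$
Thus $a<c$ and $B+2<b\le B+4$. The weight $\omega$ is log-concave on $(0,\infty)$, and
$$K=k\prod_{j=0}^{m-3}(a+2j+D)^{-1}(a+2j-D)^{-1}.\tag{4.1}$$

Karlin's theorem [Ka] states that, for $\alpha\ge1$, all minors of order at most three of the kernel $(x-y)_+^\alpha$ are nonnegative. By the substitution $x=e^{2t}$ and the Cauchy–Binet formula, the same holds for $k(t-s)$. Also $k\in C^3$, and
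$$k(t)=\sum_{j\ge0}(-1)^j\binom\alpha jC_je^{-(c+2j)|t|},\qquad C_j>0.\tag{4.2}$$
The coefficients with $j\ge2$ are nonnegative. Since $k$ is log-concave and is not an exponential on any interval, its minors of order two are strictly positive.

### 4.1. Balanced functions

Let $y$ be periodic, with a finite positive number of zeros per period, all of them sign changes. Write $y=\sum_{j\in\mathbb Z}(-1)^{j-1}y_j$, where the *bumps* $y_j\ge0$ live on consecutive nodal intervals. We also call these intervals bumps. For the function called $f$, they are $I_j=(\lambda_{j-1},\lambda_j)$.

Call $f$ **balanced** if, for every ordered pair $I,I'$ of adjacent bumps,
$$\int_{I'}\omega(|s-\lambda|)\,|f(s)|\,ds<\int_I\omega(|s-\lambda|)\,|f(s)|\,ds,\tag{4.3}$$
where $\lambda$ is the endpoint of $I$ away from $I'$. In that case $\int e^{-cs}f_j$ decreases with $j$, and $\int e^{cs}f_j$ increases.

**Lemma 4.1.** *Let $f$ be balanced, and positive just to the right of its zero $\lambda$. Let $\Psi=\sum_{i=1}^3\psi_ik(\cdot-t_i)$, where $t_1<t_2<t_3\le\lambda$, $\psi_1\ge0>\psi_2$ and $\psi_3>0$. If $\Psi(\lambda)=0$ and $\Psi\ge0$ on $(\lambda,\infty)$, then $\int_\lambda^\infty\Psi f>0$.*

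*Proof.* Take $\lambda=0$, and put $x_i=e^{2t_i}$ and $p_i=\psi_ie^{ct_i}$. The sign of $\Psi$ at infinity gives $\sum p_i\ge0$. Since $\Psi(0)=0$, the integral defining $k$ gives $y_0\in(0,1)$ with $\sum p_i(1-x_iy_0)^\alpha=0$.

For convex $\phi$, comparison with the chord through $x_2$ and $x_3$ gives
$$\sum p_i\phi(x_i)\ge\phi(x_3)\sum p_i+\frac{\phi(x_3)-\phi(x_2)}{x_3-x_2}\sum p_i(x_i-x_3).$$
The choice $\phi=(1-xy_0)^\alpha$ shows that $\sum p_i(x_i-x_3)\ge0$. The choice $\phi=x^j$ then shows that $\sum p_ix_i^j\ge0$ for all $j$.

Write $e^{cs}\Psi(s)=\beta(y)$ with $y=e^{-2s}$. By (4.2), $\beta'''\ge0$ on $(0,1)$. By a Vandermonde determinant, $\beta\not\equiv0$. The function $\Xi=2\beta+(1-y)\beta'$ is convex, with $\Xi(1)=0$ and $\Xi'(1)=\beta'(1)\le0$. So $\Xi\ge0$, which says that $\Psi/\omega$ is nonincreasing in $s$.

By log-concavity of $\omega$, the same holds for $\Psi/\omega(\cdot-\lambda')$ on $(\lambda',\infty)$, for every $\lambda'\ge0$. By (4.3), $\int_0^\infty\Psi f$ is therefore an alternating series with strictly decreasing terms. ∎

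This gives a **three-point rule**. *If $f$ is balanced and positive on $I_1$, then $g=k*f$ cannot satisfy $g(t_1)\ge0$, $g(t_2)\le0$, $g(t_3)\ge0$ at points $t_1<t_2<t_3$ of $\overline{I_1}$.*

To see this, let
$$\Psi(s)=\det\big[k(t_i-\lambda_0),\ k(t_i-\lambda_1),\ k(t_i-s)\big]_{i=1}^3=\sum\psi_ik(s-t_i).$$
The coefficients have signs $+,-,+$. Also $\Psi\le0$ on $I_1$ and $\Psi\ge0$ elsewhere. Lemma 4.1 and its reflection give $\sum\psi_ig(t_i)=\int\Psi f<0$, which proves the rule. It remains valid if the part of $f$ to the left of $I_1$ is replaced by any bounded nonpositive function.

### 4.2. Following bumps through the factors

Form a *chain* from $f$ to $w=Kf$ as follows. Apply $k$ first, then the first order factors of (4.1) one at a time, ending with the pair $(a\pm D)^{-1}$ in either order.

**Lemma 4.2.** *Let $f$ be balanced. Suppose $w=Kf$ has as many zeros per period as $f$, all sign changes. Then so does every function in the chain. At each step, each input bump meets exactly one output bump of the same sign; give it the same index. If $z=\mathcal Tf$ belongs to the chain, then for each $j$ there is a nonincreasing $\eta:\mathbb R\to[0,1]$ with*
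$$z_j\le\eta\,\mathcal Tf_j\le z_j+(\mathcal Tf_{j-1}-z_{j-1}).\tag{4.4}$$

*Proof.* *Counting.* By the three-point rule, $g=kf$ has at most two zeros in each $\overline{I_j}$. The rule also shows that each component of $\{g\ne0\}$ meets an $I_j$ of the same sign, and that each $I_j$ meets at most one such component. So $g$ has no more zeros per period than $f$.

By Rolle's theorem, the number of zeros of the output of a first order step is at most the number of sign changes of its input. The hypothesis on $w$ forces equality throughout. In particular, the zeros interlace strictly at each first order step.

*The step $k$.* Take $j=2$, and let $J_j=(\zeta_{j-1},\zeta_j)$ be the bumps of $g$. Then $\lambda_{j-1}<\zeta_j<\lambda_{j+1}$. Put
$$R_j=k(f_j-f_{j+1}+\cdots),\qquad L_j=k(f_j-f_{j-1}+\cdots),$$
so that $g=L_1-R_2=L_1-kf_2+R_3$.

We claim that $Q=R_3/kf_2$ is positive and nondecreasing on $(-\infty,\max(\lambda_2,\zeta_2)]$. We also use the reflected and index-shifted versions of this claim.

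Lemma 4.1 with $\psi_1=0$ shows that $R_3(t)/k(t-\lambda_2)$ increases for $t\le\lambda_2$. Its limit at $-\infty$ is $\int_{\lambda_2}^\infty e^{-c(s-\lambda_2)}f>0$. The ratio $k(\cdot-\lambda_2)/kf_2$ also increases. This proves the claim for $t\le\lambda_2$. By reflection, $L_1/kf_2$ is positive and nonincreasing for $t\ge\lambda_1$.

Suppose $\zeta_2>\lambda_2$. Since $g<0$ on $[\lambda_2,\zeta_2)$, we have $Q=1-L_1/kf_2+g/kf_2<Q(\zeta_2)$ there. If monotonicity failed, there would be $\lambda_2\le t_1<t_2<\zeta_2$ with $0<Q(t_2)\le Q(t_1)$. Then $R_3-Q(t_2)kf_2$ would violate the three-point rule on $\overline{I_3}$, at $t_1,t_2,\zeta_2$. This proves the claim.

Take $\eta=(1-Q)\mathbf 1_{t<\zeta_2}$, so that $\eta\,kf_2=R_2\mathbf 1_{t<\zeta_2}$. It is nonnegative because $R_2(\zeta_2)=L_1(\zeta_2)>0$. On $(\zeta_0,\zeta_2)$ we have
$$R_2=g_2-g_1+L_1,\qquad L_1=kf_1-L_0\le kf_1,$$
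and $L_1\ge0$ on $J_2$. For $t\le\zeta_0$ we have $R_2=kf_1-R_1\le kf_1$. This proves (4.4) for this step.

*First order steps.* Let $z=\mathcal Ty$, and now let $\zeta_j$ be the zero of $z$ in the bump $y_j$. Put
$$\mathsf e_j=\mathcal T(y_j\mathbf 1_{t<\zeta_j})\ \text{ if }\mathcal T=(d+D)^{-1},\qquad \mathsf e_j=\mathcal T(y_{j-1}\mathbf 1_{t>\zeta_{j-1}})\ \text{ if }\mathcal T=(d-D)^{-1}.$$
Applying $d\pm D$ shows that $\mathcal Ty_j=z_j+\mathsf e_j+\mathsf e_{j+1}$. The exponential form of the kernel shows that $\eta=1-\mathsf e_{j+1}/\mathcal Ty_j$ is nonincreasing; extend it monotonically where $\mathcal Ty_j=0$. Then $\eta\,\mathcal Ty_j=z_j+\mathsf e_j$ and $0\le\mathsf e_j\le\mathcal Ty_{j-1}-z_{j-1}$. This is (4.4) for a single step.

*Composition.* Suppose (4.4) holds for $z=\mathcal Tf$ with $\eta$, and for the next step $\hat z=\hat{\mathcal T}z$ with $\hat\eta$. The kernel of $\hat{\mathcal T}$ is log-concave, so
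$$\tilde\eta=\hat{\mathcal T}(\eta\,\mathcal Tf_j)/\hat{\mathcal T}\mathcal Tf_j$$
is nonincreasing. Apply $\hat{\mathcal T}$ to (4.4) and multiply by $\hat\eta$. This gives (4.4) for $\hat{\mathcal T}\mathcal T$, with the function $\hat\eta\tilde\eta$. ∎

We record two consequences. Put
$$S=M\sup\,(a-D)K,\qquad \kappa=M/\Theta(0),\qquad \varphi(x)=S\,\frac{1-e^{-ax}}a,\qquad \mu_j=\int f_j .$$
Let $\lambda$ be the zero between $w_1$ and $w_2$. On these two bumps, $z=(a-D)w$ is positive only within its own first bump. So (4.4) gives $z\le S\mu_1/M$ there. Integrating from $\lambda$, we get, on the respective bumps,
$$Mw_1(t)\le\mu_1\varphi(\lambda-t),\qquad Mw_2(t)\le\mu_1|\varphi(\lambda-t)|.\tag{4.5}$$
Next, (4.4) for $w$ gives $\eta(\lambda)Kf_2(\lambda)\le K(0)\mu_1$ and $\int w_2\le\eta(\lambda)\mu_2/\Theta(0)$. Hence
$$Kf_2(\lambda)\le\kappa\,K(0)\,\mu_1\cdot\frac{\mu_2}{M\int w_2}.\tag{4.6}$$

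### 4.3. An elementary inequality

When $Pw=Vw$ and $V\le M$, the bounds (4.5) and (4.6) become bounds on $f$. The next lemma shows that they imply (4.3) with a uniform margin.

**Lemma 4.3.** *There is $\varepsilon_*>0$ with the following property. Let $\nu\ge0$ on $(0,\ell)$ and $\tilde\nu\ge0$ on $(0,\infty)$ satisfy*
$$\int\nu\ge1-\varepsilon_*,\qquad \nu(x)\le\varphi(\min(x,\ell-x))+\varepsilon_*,$$
$$\tilde\nu(x)\le|\varphi(-x)|+\varepsilon_*e^{ax},\qquad \int K\tilde\nu\le(\kappa+\varepsilon_*)K(0).$$
*Then $\ell\ge4/B$ and $\int\omega(\ell+x)\tilde\nu(x)\,dx\le(1-\varepsilon_*)\int\omega\nu$.*

*Proof.* *Step 1: the constants.* A beta integral gives
$$K_{a,b}(0)=\frac{\Gamma(a)\,\Gamma(\sigma-\frac12)}{2\sqrt\pi\,\Gamma(b-1)\,\Gamma(\sigma)} .$$
By Fourier inversion and Cauchy–Schwarz, $S\le M\sqrt{K_{a,b}(0)K_{a+2,b}(0)}$. We use the classical bounds $\sqrt{x-1/4}<\Gamma(x+\frac12)/\Gamma(x)<\sqrt x$, together with $(\sigma-\frac34)(\sigma-\frac74)\ge(\sigma-\frac43)^2$ for $\sigma\ge3$. They give
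$$\hat S:=\frac S{B^2}\le\frac{b(b-1)\sqrt{1+1/a}}{B^2\sqrt{4\pi(\sigma-4/3)}},\qquad \kappa\le\frac ba\sqrt{\frac b{a-1/2}}.\tag{4.7}$$

For fixed $m$, the first bound decreases in $a$ and has no interior maximum in $\sigma$. For $m=3,4,5$, evaluate it at $\sigma=m$ and $\sigma=m+1$, with $a=25,12,7$ respectively. For $m\ge6$, use $b\le B+4$ and $\sigma>m$. The result is
$$\hat S<0.247\ \ (m=3),\qquad \hat S<0.22\ \ (m=4),\qquad \hat S<0.213\ \ (m\ge5).$$
In all cases $B\ge15$.

Put $q=a/B$ and $\Phi(x)=\int_0^x\varphi$. Then
$$\Phi(x)=\hat S\,\Phi_q(Bx),\qquad \Phi_q(X)=(qX-1+e^{-qX})/q^2,$$
and $\Phi_q$ decreases in $q$.

*Step 2: a lower bound for $\int\omega\nu$.* The maximum of $\omega=4e^{-Bx}\sinh^2x$ is at $x_*=\operatorname{artanh}(2/B)\in[2/B,2.02/B]$. Let $\ell_1=X/B$, where $X\ge4.1$ and
$$\hat S\,\big(\Phi_q(2)+\Phi_q(X-2)\big)<1.\tag{4.8}$$
By convexity, $2\Phi(\ell_1/2)\le\Phi(x_*)+\Phi(\ell_1-x_*)<1$. So $\ell\ge\ell_1$ if $\varepsilon_*$ is small. We claim that
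$$\frac{\int\omega\nu}{\omega(\ell)}\ \ge\ \mathcal R:=\frac1{\omega(\ell_1)}\int_0^{\ell_1}\omega(x)\,\varphi(\min(x,\ell_1-x))\,dx .$$

Let $(r,\ell_1-r')$ be a nonempty superlevel set $\{\omega>\Lambda\omega(\ell_1)\}$ in $(0,\ell_1)$. By log-concavity, $\omega>\Lambda\omega(\ell)$ on $(r,\ell-r')$. For small $\varepsilon_*$, the $\nu$-mass of this interval is at least
$$\Phi(x_*)-\Phi(r)+\Phi(\ell_1-x_*)-\Phi(r')\ \ge\ \int_r^{\ell_1-r'}\varphi(\min(x,\ell_1-x))\,dx .$$
Integrating in $\Lambda$ proves the claim. In this step we may also enlarge $\varphi$, by increasing $\hat S$ or decreasing $q$.

*Step 3: the case $q\ge2/3$.* This includes $m=3,4$. Here $a\ge12$, $B\ge18$ and $b\le\frac32a+4$. So (4.7) gives $\kappa<2.54$, and $\kappa<1.54$ if $m=3$.

Apply Jensen's inequality to the integral defining $K_{a,b}$. For $x\ge0$,
$$\frac{K(x)}{K(0)}\ge e^{-ax}\Big(1+\frac{a(1-e^{-2x})}{2(\sigma-1)}\Big)^{\sigma-1}\ge e^{-cx}\Big(1+\frac{c(1-e^{-2x})}4\Big)^2\ge\frac{\omega(\ell+x)}{\omega(\ell)} .$$
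The middle step lowers $\sigma$ to $3$ and then raises $a$ to $c$. The last step uses $\ell\ge x_*$. It therefore suffices to prove $\mathcal R>\kappa$.

Use Step 2 with $q=2/3$ and the values in the table below. Since $\ell_1\le0.3$, we have $(\ell_1/\sinh\ell_1)^2>0.97$. Hence
$$\mathcal R\ge0.97\cdot\tfrac32\hat S\,X^{-2}e^X\,\mathcal I,\qquad \mathcal I=\int_0^Xx^2e^{-x}\big(1-e^{-\frac23\min(x,X-x)}\big)dx .$$

| | $\hat S$ | $X$ | left side of (4.8) | $\mathcal I$ | $\mathcal R$ |
|---|---|---|---|---|---|
| $m=3$ | $0.247$ | $5.1$ | $<0.996$ | $>1.08$ | $>2.4$ |
| $m\ge4$ | $0.22$ | $5.4$ | $<0.975$ | $>1.14$ | $>2.7$ |

In both rows $\mathcal R>\kappa$.

*Step 4: the case $q<2/3$.* Now $m\ge5$. We have $\omega(\ell+x)/\omega(\ell)\le\omega(\ell_1+x)/\omega(\ell_1)$. By Step 2 and the pointwise bound on $\tilde\nu$, it suffices to prove
$$\int_0^\infty\omega(x)\,\varphi(\min(x,\ell_1-x))\,dx>0 .$$
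For all $x>0$ we have $\varphi(\min(x,\ell_1-x))\ge\varphi(x)\varphi(\ell_1-x)/\varphi(\ell_1)$. The Laplace transform of $\omega$ is $\hat\omega(z)=8/((B+z)^3-4(B+z))$. So it is enough that
$$e^{qX}>\frac{\hat\omega(-a)-\hat\omega(0)}{\hat\omega(0)-\hat\omega(a)} .$$

With $d=B-a=2m-2$, the right side is at most
$$\frac{(3-3q+q^2)(1+q)^3}{(3+3q+q^2)(1-q)^3}\cdot\frac{d^2}{d^2-4}.$$
Also $4/(d^2-4)\le q/7$. This follows from $a>7$ when $d=8,10$, and from $a\ge3$ when $d\ge12$. So it is enough that
$$X>X_*(q):=\frac17+\frac1q\log\frac{(3-3q+q^2)(1+q)^3}{(3+3q+q^2)(1-q)^3}.$$

The logarithm vanishes at $0$. Its derivative $\frac6{1-q^2}-2+\frac{2q^4}{9-3q^2+q^4}$ increases, so $X_*$ increases. On each interval below, we evaluate $X_*$ at the right endpoint and $\Phi_q$ at the left endpoint.

| $q$ in | $(0,\frac14]$ | $[\frac14,\frac25]$ | $[\frac25,\frac12]$ | $[\frac12,\frac35]$ | $[\frac35,\frac23]$ |
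|---|---|---|---|---|---|
| choice of $X>X_*$ | $4.28$ | $4.50$ | $4.74$ | $5.09$ | $5.40$ |
| bound for $\Phi_q(2)+\Phi_q(X-2)$ | $4.60$ | $4.27$ | $4.25$ | $4.51$ | $4.65$ |

Since $0.213\cdot4.65<1$, condition (4.8) holds. All the inequalities needed are strict, so a small $\varepsilon_*$ exists. ∎

### 4.4. Periodic solutions have uniformly simple zeros

Fix $c<\gamma<\gamma_1<\gamma_2<b$, and put
$$N_w(t)=\sup_se^{-\gamma|t-s|}|w(s)| .$$
An *$\varepsilon$-perturbation* is a symmetric operator on $L^2(\mathbb R/R\mathbb Z)$ of the form
$$Ey=E_0y+\int_{\mathbb R}E(\cdot,s)y(s)\,ds,$$
where $E_0$ is a constant with $|E_0|\le\varepsilon$, and the kernel is smooth with $|E|+|\partial_tE|\le\varepsilon e^{-\gamma_1|t-s|}$.

**Lemma 4.4.** *Given $V_0,V_1>0$, there are $\delta,\varepsilon>0$ with the following property, for every period $R$. Let $V$ be smooth and $R$-periodic, with $V_0\le V\le M$ and $|V'|\le V_1$. Let $E$ be an $\varepsilon$-perturbation. Then every $R$-periodic solution of $Pw=(V+E)w$ satisfies*
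$$|w|+|w'|\ge\delta N_w.\tag{4.9}$$

*Proof.* Let $w\ne0$ and $f=Pw$. By interior estimates, the first three derivatives of $w$ are $O(N_w)$. Also $f-Vw$ and its derivative are $O(\varepsilon N_w)$. We write $o(1)$ for quantities that tend to $0$ with $\varepsilon$, for fixed $\delta$.

*Step 1: good solutions.* Suppose (4.9) holds. Then the zeros of $w$ are uniformly separated, and
$$|w|\ge C_\delta^{-1}\min\big(1,\operatorname{dist}(\cdot,\{w=0\})\big)N_w .$$
For small $\varepsilon$, the zeros of $f$ are simple and correspond bijectively to those of $w$, at distance $o(1)$. If there are no zeros, then $|K'|\le aK$ gives $|w'|\le a|w|$, and so $N_w=|w|$.

Call $w$ *good* if (4.9) holds and, when $w$ has zeros, both of the following hold:

- $f$ is balanced;
- for both chains, the bump $w_j$ indexed by Lemma 4.2 is the one lying within $o(1)$ of $I_j$.

Let $w$ be good, with zeros. Then
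$$f_j(t)\le Mw_j(t)+o(1)\sup_{|s-t|\le1}w_j(s),\qquad \mu_j\le(M+o(1))\int w_j.\tag{4.10}$$
Combine this with (4.5), its reflection, and (4.6). For $\varepsilon\le\varepsilon(\delta)$, the functions $\nu=f_1(\lambda_0+\cdot)/\mu_1$ and $\tilde\nu=f_2(\lambda_1+\cdot)/\mu_1$ satisfy the hypotheses of Lemma 4.3. The same applies to every ordered pair of adjacent bumps. So the bumps of $f$ have length at least $4/B$, and (4.3) holds with the extra factor $1-\varepsilon_*$.

*Step 2: improving (4.9).* We claim that for some $\delta<\frac12$ and small $\varepsilon$, good solutions satisfy (4.9) with $2\delta$ in place of $\delta$.

Otherwise there are good solutions $w^i$, with $\delta_i\to0$ and $\varepsilon_i$ as small as we like relative to $\delta_i$, and points $t_i$ where the improvement fails. Normalize and translate so that the supremum defining $N_{w^i}(t_i)$ is attained at $0$, with $|w^i(0)|=1$. By symmetry assume $t_i\ge0$. Then $|w^i(s)|\le e^{\gamma(|s-t_i|-t_i)}$.

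A subsequence converges locally to a solution $w\not\equiv0$ of an equation $Pw=Vw=:f$. We may assume that the zero sets converge too.

The limit $w$ vanishes on no interval. For integer $\sigma$ this is ODE uniqueness. Otherwise, suppose after a translation that $w=Pw=0$ near $0$. Then for small $t$,
$$\sum_jd_j\Big(e^{(b+2j)t}\int_0^\infty e^{-(b+2j)s}w\,ds+e^{-(b+2j)t}\int_{-\infty}^0e^{(b+2j)s}w\,ds\Big)=0 .$$
Continue this identity to imaginary $t$ and take mean values. All the integrals vanish, so $w\equiv0$ by the Weierstrass theorem.

*Case (i): $t_i\to t_*$.* Then $w$ and $z=(a+D)w$ both vanish at $t_*$. By the interlacing in Lemma 4.2, $e^{at}|w^i|$ is unimodal on each bump of $w^i$. Likewise $e^{-at}|z^i|$ is unimodal on each bump of $z^i=(a+D)w^i$. A limit of nonnegative unimodal functions that vanishes at an interior point vanishes on one side of that point.

Hence $t_*$ is a limit of zeros of $w^i$. The neighboring zeros of $z^i$ are the maximum points of $e^{at}|w^i|$ on the two adjacent bumps. They stay away from $t_*$, since otherwise $w$ would vanish on an interval. But then $z$ vanishes on one side of $t_*$, and so does $w$. This is a contradiction.

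*Case (ii): $t_i\to\infty$.* Then $|w|\le e^{-\gamma t}$, with $\gamma>c$. The limiting zeros are bounded above, because otherwise the positive numbers $\int e^{cs}f_j$ would be nondecreasing and tend to $0$. So a bump $I_1^i$, say positive, converges to an interval $(\lambda,\infty)$ with $\lambda\ge-\infty$.

The symbol $\Theta(z)/(c+z)$ is holomorphic for $|\operatorname{Re}z|<b$. So $A^i=(c+D)^{-1}Pw^i$ converges locally to a function $A=O(e^{-\gamma t})$ with $(c+D)A=f$. Therefore
$$e^{ct}A(t)=-\int_t^\infty e^{cs}f\,ds<0\qquad(t>\lambda).$$

On the other hand, $e^{at}w\to0$ as $t\to\infty$. By unimodality and (4.10), $f^i\le Ce^{-at}$ on $I_1^i$ beyond a fixed point. So there is a fixed $t'>\lambda$ beyond which $f_1^i$ has at most the fraction $\varepsilon_*$ of its mass. Apply Lemma 4.3, reflected, to the remaining part of $f^i_1$. It gives
$$\int e^{cs}f_0^i\,ds\le\int_{s<t'}e^{cs}f_1^i\,ds .$$
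The alternating series then gives $A^i(t')\ge0$, a contradiction. The claim follows.

*Step 3: continuation.* Along a continuous family of solutions, the zeros of all functions in the chain move continuously as long as Lemma 4.2 applies. So Steps 1 and 2 show that goodness is both open and closed. We use these steps with $V_0$ decreased by a fixed factor and $\varepsilon$ increased by a fixed factor.

Consider the eigenvalue problems
$$\mu\,Py=\big[(1-\theta)(V+E)+\theta(M+\|E\|)\big]y,\qquad0\le\theta\le1 .$$
First rotate $w$ within its eigenspace, so that it starts an analytic eigenbranch (Rellich's theorem) with $\mu(0)=1$. The bracket is nondecreasing in $\theta$, so $1\le\mu(\theta)\le(M+\|E\|)/\Theta(0)$. After division by $\mu(\theta)$, every equation along the branch is of the admissible type.

At $\theta=1$ the eigenfunction is a constant or a sinusoid. Constants are good. For a sinusoid, decrease the frequency continuously. At small frequency it satisfies (4.9) and is balanced. Its indexing is correct, since the phase shifts of the factors $(d\pm D)^{-1}$ cancel in pairs. So it is good, and therefore $w$ is good. ∎

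### 4.5. Proof of Proposition B

Suppose that $w\not\equiv0$, $w(0)=w'(0)=0$ and $|w|\le Ce^{\varepsilon|t|}$. We make a damped version of $w$ an eigenfunction of a small symmetric perturbation of $P-V$. We then use spectral averaging.

*The perturbation.* Put $\tilde w=w/\cosh(2\varepsilon t)$ and $r=(P-V)\tilde w$. For $i\in\mathbb Z$ let
$$\phi_i=\tilde w\cosh^{-2}(\gamma_2(t-i)),\qquad n_i^2=\langle\phi_i,\tilde w\rangle>0 .$$
Split $r=\sum r_i$ by a smooth partition of unity, with $r_i$ supported in $[i-1,i+1]$.

The function $r$ is the commutator of $P$ with $1/\cosh(2\varepsilon t)$, applied to $w$. So interior estimates give $|r_i^{(l)}|\le C_l\varepsilon n_i$. They also give $|\phi_i^{(l)}|\le C_ln_ie^{-\gamma_2|t-i|}$. The constants do not depend on $w$ or on small $\varepsilon$.

The symmetric operators
$$E^i=n_i^{-2}(r_i\otimes\phi_i+\phi_i\otimes r_i)-n_i^{-4}\langle r_i,\tilde w\rangle\,\phi_i\otimes\phi_i$$
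satisfy $E^i\tilde w=r_i$. Their kernels, with derivatives, are $O(\varepsilon e^{-\gamma_2|t-i|-\gamma_2|s-i|})$.

For a large integer $R$, let $E_R$ and $w_R$ be the $R$-periodizations of $\sum_{|i|\le R/4}E^i$ and $\tilde w$. Let $V_R$ be a smooth $R$-periodic potential equal to $V$ on $[-R/3,R/3]$, with $\inf V\le V_R\le M$ and uniformly bounded derivative. Then $E_R$ is a $C\varepsilon$-perturbation, and $(P-V_R-E_R)w_R$ is exponentially small in $R$. Fix $\varepsilon$ so that $C\varepsilon$ is at most half the threshold of Lemma 4.4.

*Spectral averaging.* Choose $\psi\in C_c^\infty$ with $\langle\psi,\tilde w\rangle=1$. Since $\tilde w(0)=\tilde w'(0)=0$, there are $\psi_0,\psi_1\in C_c^\infty$ orthogonal to $\tilde w$ which approximate the functionals $y(0)$ and $y'(0)$ on $C^2_{\rm loc}$ as well as we like. To obtain them, mollify and subtract a small multiple of $\psi$.

Put $U=\psi_0\otimes\psi_0+\psi_1\otimes\psi_1$. On $L^2(\mathbb R/R\mathbb Z)$ consider
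$$\mathcal L_\theta=P-V_R-E_R+\theta U,\qquad0\le\theta\le\theta_0,$$
with $\theta_0$ small and independent of $R$. Let $\Lambda_j(\theta)$ and $y_j(\theta)$ be its analytic eigenvalue branches and orthonormal eigenfunctions. If $|\Lambda_j|\le R^{-2}$, then Lemma 4.4 applies to $y_j$. It gives
$$\langle\psi,y_j\rangle^2\le CN_{y_j}(0)^2\le C\langle Uy_j,y_j\rangle=C\Lambda_j'(\theta).$$

For every $\theta$, the function $\mathcal L_\theta w_R$ is exponentially small, $\|w_R\|_2\le C$, and $\langle\psi,w_R\rangle\to1$. Hence
$$C^{-1}\le\sum_{|\Lambda_j|\le R^{-2}}\langle\psi,y_j\rangle^2\le C\sum_j\Lambda_j'(\theta)\,\mathbf 1_{|\Lambda_j(\theta)|\le R^{-2}} .$$
The branches are nondecreasing, and only $O(R)$ of them ever lie below $1$. Integrating in $\theta$ gives $\theta_0\le C/R$. This is false for large $R$. ∎

## 5. Proof of Theorems 1 and 2

**Step 1: periodic solutions have planar potentials.** In Range I this follows from Proposition A.

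In Range II, let $V=pv^{p-1}$ have period $T$. The operators $\Theta(z+D)-V$ on $\mathbb R/T\mathbb Z$ form a holomorphic Fredholm family of index $0$. A noninvertible point with $z\in i\mathbb R$ yields a bounded solution of $Pw=Vw$. By Proposition B there are at most two such points modulo $2\pi i/T$.

So the noninvertible points are discrete, and they avoid the lines $\operatorname{Re}z=\pm\gamma$ for small $\gamma>0$. The Floquet decomposition gives $G_\pm$, and Proposition B gives $\dim\mathcal E\le2$.

**Step 2: rigidity.** In Range II, (2.4) and Proposition B show that
$$v\mapsto(v(0),v'(0))\tag{5.1}$$
is injective on $\mathcal S$.

In Range I, let $v_i\ne\tilde v_i$ in $\mathcal S$ both converge to $v\in\mathcal S$. Put $w_i=(\tilde v_i-v_i)/\|\tilde v_i-v_i\|_{\mathcal X}$. By (2.5) and Proposition A, the norms of $[P,\chi]w_i$ are bounded below. The commutator is compact. So a subsequence converges, weakly in $\mathcal X$ and in $C^\infty_{\rm loc}$, to a nonzero $w$ in the space $\mathcal E$ of $pv^{p-1}$.

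By (N2), it follows that (5.1) is injective near $v_{\rm cyl}$. We also obtain:

**(R)** In Range I, two solutions in $\mathcal S$ that are near a nonconstant $v\in\mathcal S$ and have the same $H$ are translates of each other by a small amount.

Indeed, translate them so that they agree at a point $t_0$ where $v'(t_0)\ne0$. If they still differed along a sequence, the limit $w$ would satisfy $w(t_0)=0$. By (2.3) it would also satisfy $W(v',w)=0$. This contradicts (N1).

**Step 3: a neighborhood of $v_{\rm cyl}$.** Apply the Crandall–Rabinowitz theorem [CR] to even periodic functions, with the frequency as parameter. It gives a smooth branch of solutions
$$v^\epsilon=v_{\rm cyl}+\epsilon\cos(\xi_\epsilon t)+O(\epsilon^2).$$
The curves $(v^\epsilon,(v^\epsilon)')$ wind once around $(v_{\rm cyl},0)$ and shrink to it. So they cover a neighborhood of that point. By injectivity of (5.1), every element of $\mathcal S$ near $v_{\rm cyl}$ is a translate of some $v^\epsilon$ with $\epsilon\ge0$ small.

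By (2.3) and (N2), the smooth function $H(v^\epsilon)$ has a nondegenerate critical point at $\epsilon=0$. So it is strictly monotone for small $\epsilon\ge0$.

**Step 4: every $v\in\mathcal S$ is periodic.** If translates of $v$ accumulate at $v_{\rm cyl}$, this follows from Step 3. Suppose they do not.

In Range I, some translates $v(\cdot+t_i)$ with $t_i\to\infty$ converge to a nonconstant element of $\mathcal S$. Apply (R) to two of them that are far apart. This gives a period.

In Range II, injectivity of (5.1) shows that $v$ is symmetric about each critical point. Also $v$ is not eventually monotone, since it would then converge to $v_{\rm cyl}$. So it has two critical points, and it is periodic. Its critical points are nondegenerate, by Proposition B applied to $v'$.

**Step 5: continuation.** Let $v=y_0(\cdot/T_0)$ be nonconstant, with least period $T_0$. For $1$-periodic $y$ in a high Sobolev space, consider the system in $(y,T,\mu)$
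$$\Theta(D/T)y-y^p+\mu y_0'=0,\qquad \int_0^1yy_0'=0,\qquad \mathcal H(y(\cdot/T))=h .$$
Pairing the first equation with $y'$ shows that $\mu=0$ for solutions near $y_0$.

The linearization at $(y_0,T_0,0)$ is Fredholm of index $0$. Let $(\dot y,\dot T,\dot\mu)$ lie in its kernel. Pairing with $y_0'$ gives $\dot\mu=0$. Then
$$w=\dot y(t/T_0)-\dot T\,T_0^{-1}\,t\,v'(t)$$
belongs to $\mathcal E$, and $W(v',w)=0$ by (2.3). By (N1), $w\in\mathbb Rv'$. This forces $\dot T=0$, and then $\dot y=0$.

The implicit function theorem gives a smooth branch of periodic solutions, one for each $h$ near $H(v)$. Every element of $\mathcal S$ near $v$ is a translate of one of them. In Range I this follows from (R). In Range II, a nearby solution has critical points near two consecutive critical points of $v$. So it has a period near $T_0$, and local uniqueness applies.

**Step 6: counting.** By Step 5, $H$ cannot attain its maximum or minimum over $\overline{\mathcal S}$ at a nonconstant element of $\mathcal S$. By Lemma 2.1, all such elements satisfy $0<H<H_{\rm cyl}$.

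For $0<h<H_{\rm cyl}$, compactness and Step 5 show that the number of solutions with $H=h$, up to translation, is finite and locally constant in $h$. As $h\uparrow H_{\rm cyl}$, these solutions converge to $v_{\rm cyl}$. By Step 3 the number is one.

In particular, $v(-t)$ is a translate of $v$, so each solution has an even translate. By local uniqueness, the branch of Step 5 through an even solution consists of even solutions $v_h$. By (2.3), $W(v_h',\partial_hv_h)=-1$. Therefore
$$\mathcal E=\operatorname{span}\{v_h',\partial_hv_h\}.\tag{5.2}$$

**Step 7: shape.** Consider $w\mapsto K(pv_h^{p-1}w)$ on odd $T_h$-periodic functions. By (5.2), it has $1$ as a simple eigenvalue, with eigenfunction $v_h'$. This is the largest eigenvalue for $h$ near $H_{\rm cyl}$. By continuity and simplicity, it is the largest for all $h$.

The product expansion of $\cosh t-\theta_1$ shows that $K$ is completely monotone in $t^2$. So $K$ is a positive mixture of Gaussians, and its periodization $K^{\rm per}$ is strictly decreasing on $(0,T_h/2)$. Thus $K^{\rm per}(t-s)-K^{\rm per}(t+s)>0$ on $(0,T_h/2)^2$. By the Perron–Frobenius theorem, $v_h'$ has no zero in $(0,T_h/2)$.

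Normalize $v_h$ to have its maximum at $0$. Equation (1.2) gives $v_h(0)\ge v_{\rm cyl}$. So every limit as $h\to0$ is $v_{\rm sph}$, and $T_h\to\infty$. This proves Theorem 1. ∎

**Proof of Theorem 2.** The radial part of $w$ is covered by (5.2) and (N2). For the other components we compare with $\phi_++\phi_-$, as in [Kö].

Let $V=pv_h^{p-1}$. A component of degree $l\ge1$ satisfies $w_l=K_l(Vw_l)$, so $|w_l|\le K_1(V|w_l|)$ by (2.1). The ratio $|w_l|/(\phi_++\phi_-)$ tends to $0$ at infinity, so it attains its maximum. By Lemma 2.2 and $K_1>0$, the ratio is constant. Hence it is zero. ∎

## 6. Proof of Theorem 3

By [JX, Theorem 1.3 and Lemma 4.2], we have $|\nabla^ju|\le C_j|x|^{-a-j}$ near $0$. We also have $u=\bar u(|x|)(1+O(|x|))$, where the bar denotes the spherical mean.

Choose $f$ equal to $e^{-bt}\,\overline{u^p}(e^{-t})$ for large $t$, with $\inf f>0$ and with $f$ and all its derivatives bounded. Put $v=Kf$. Averaging the equation over spheres gives $v=e^{-at}\bar u(e^{-t})+O(e^{-at})$ as $t\to\infty$. Hence
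$$Pv=v^p+O(\min(1,e^{-\delta t})),\qquad\delta=\min(1,a).$$

It follows that $H_v(t)=h+O(e^{-\delta t})$ for some $h$. Every limit of the translates $v(t+\cdot)$ as $t\to\infty$ lies in $\mathcal S$ and has $H=h$. By Theorem 1, it is a translate of $v_h$.

Let $\ell=T_h+1$, or $\ell=1$ if $v_h$ is constant. Then
$$d(t):=\min_\tau\|v(t+\cdot)-v_h(\tau+t+\cdot)\|_{L^2(-\ell,\ell)}\longrightarrow0\qquad(t\to\infty).$$
If $v_h$ is nonconstant, optimal phases $\tau$ at $t$ and $t+1$ differ by at most $C(d(t)+d(t+1))$ modulo $T_h$. This is because the two windows overlap in more than a period.

Let $\gamma$ be an exponent for which $pv_h^{p-1}$ is planar, and fix $0<3\alpha<\min(\gamma,\delta)$. We claim that $d(t)=O(e^{-\alpha t})$.

Otherwise $d(s_i)e^{\alpha s_i}\to\infty$ along some sequence. Let $t_i$ maximize $d(t)e^{-\alpha|t-s_i|}$, and put $d_i=d(t_i)$. Then
$$d_ie^{\alpha t_i}\to\infty,\qquad d(t_i+s)\le d_ie^{\alpha|s|}.$$
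With $\tau_i$ an optimal phase at $t_i$, put
$$w_i=\big(v(t_i+\cdot)-v_h(\tau_i+t_i+\cdot)\big)/d_i .$$

Summing the phase increments gives $\|w_i\|_{L^2(s-1,s+1)}\le Ce^{2\alpha|s|}$. The error in the equation for $w_i$ is $o(1)e^{2\alpha|s|}$. Pass to a subsequence along which $v_h(\tau_i+t_i+\cdot)$ converges to a translate $v_*$ of $v_h$. By interior estimates, we may assume that $w_i$ converges in $\cosh(\gamma t)H^\sigma$ to some $w$ in the space $\mathcal E$ of $pv_*^{p-1}$.

We have $\|w\|_{L^2(-\ell,\ell)}=1$. Optimality of the phase gives $w\perp v_*'$ in $L^2(-\ell,\ell)$. Moreover $\mathcal H(v(t_i+\cdot))-h=o(d_i^2)$. There are two cases.

- If $v_*$ is nonconstant, (2.3) gives $W(v_*',w)=0$. By (N1), $w\in\mathbb Rv_*'$, so $w=0$.
- If $v_*$ is constant, the second order terms of (2.3) give $W(w',w)=0$. By (N2), $w=0$.

Both contradict the normalization of $w$. This proves the claim.

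The optimal phases therefore converge exponentially fast, when $v_h$ is nonconstant. In both cases, $v-v_h(\cdot+\tau)$ decays exponentially in local $L^2$ norms, for some $\tau$. By interpolation it decays exponentially pointwise. Since $v_h$ is even, the theorem follows with $u_*=|x|^{-a}v_h(\log|x|-\tau)$ and a smaller $\alpha$. Uniqueness holds because two periodic functions that are asymptotic to each other coincide. ∎

## References

[A+] J. H. Andrade, A. DelaTorre, J. M. do Ó, J. Ratzkin, J. Wei, *Classification of fractional, singular Yamabe metrics on a twice punctured sphere I*, arXiv:2511.05225.

[B] F. G. Bogo, *Global classification of the flat singular Escobar–Yamabe equation*, arXiv:2611.11400.

[CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).

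[CLO] W. Chen, C. Li, B. Ou, *Classification of solutions for an integral equation*, Comm. Pure Appl. Math. 59 (2006).

[CR] M. Crandall, P. Rabinowitz, *Bifurcation from simple eigenvalues*, J. Funct. Anal. 8 (1971).

[FK] R. L. Frank, T. König, *Classification of positive singular solutions to a nonlinear biharmonic equation with critical exponent*, Anal. PDE 12 (2019).

[FLS] R. L. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016).

[JLX] T. Jin, Y. Liao, J. Xiong, *Classification and asymptotics for the boundary Yamabe equation with an isolated singularity*, arXiv:2611.07636.

[JX] T. Jin, J. Xiong, *Asymptotic symmetry and local behavior of solutions of higher order conformally invariant equations with isolated singularities*, arXiv:1901.01678.

[Ka] S. Karlin, *Total positivity, absorption probabilities and applications*, Trans. Amer. Math. Soc. 111 (1964).

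[KMPS] N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, *Refined asymptotics for constant scalar curvature metrics with isolated singularities*, Invent. Math. 135 (1999).

[Kö] T. König, *Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation*, arXiv:2612.02331.

[Li] Y. Y. Li, *Remark on some conformally invariant integral equations: the method of moving spheres*, J. Eur. Math. Soc. 6 (2004).

[P] V. M. Popov, *Absolute stability of nonlinear systems of automatic control*, Automation and Remote Control 22 (1961).
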